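\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Proposition}{Proposition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}
\title[Ionization and Floquet bound states]{Ionization and Floquet bound states in compactly supported time-periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a quantum particle in $\RR^d$ must escape when it is driven by a compactly supported potential with finitely many harmonics in time. For forcing $W(x)f(t)$, with $W$ Lipschitz on a Lipschitz domain with connected exterior, we prove that there is no Floquet bound state if the zeros of $W$ inside the domain have order less than two. The amplitude and the frequency are arbitrary, no symmetry is needed, and $W$ may change sign. The binding potential may be of Coulomb type. If it is bounded and of short range, the system ionizes completely.

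Order two cannot be allowed. In every dimension and for every frequency we construct $V,W\in C_c^\infty$, with $W$ positive in a ball except for a nondegenerate zero at the center, such that $V+2W\cos\omega t$ has a Floquet bound state.

\medskip
\noindent{\bf Keywords:} Ionization, Floquet theory, bound states in the continuum, Carleman estimates, entire functions.
\end{abstract}

\section{Introduction}

Let $\psi(x,t)$, $x\in\RR^d$, $d\ge1$, solve
\begin{equation}\label{schr}
i\frac{\partial\psi}{\partial t}=\big(-\Delta+V(x)+\Omega(x,t)\big)\psi,\qquad \psi(\cdot,0)=\psi_0\in L^2(\RR^d),
\end{equation}
where the forcing is real and has finitely many harmonics:
\begin{equation}\label{Om}
\Omega(x,t)=\sum_{|j|\le N}\Omega_j(x)e^{ij\omega t},\qquad \Omega_{-j}=\overline{\Omega_j}\in L^\infty,\quad N\ge1,\quad\omega>0 .
\end{equation}
The $\Omega_j$ vanish outside a compact set $D$. We assume that its interior $D^\circ$ is nonempty and that $\RR^d\setminus D$ has no bounded component.

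The binding potential $V$ is real. It is the sum of a bounded function and, if $d\ge3$, of finitely many Coulomb terms $Z_k/|x-x_k|$. Outside some ball it is continuous and $O(|x|^{-1})$. Writing $\|\cdot\|$ for the norm of $L^2(\RR^d)$, we have by Hardy's inequality
\begin{equation}\label{hardy}
\|Vv\|\le C\|v\|_{H^1}.
\end{equation}

\emph{Complete ionization} means that $\int_B|\psi(x,t)|^2dx\to0$ as $t\to\infty$, for every ball $B$ and every $\psi_0$. A \emph{Floquet bound state} is a nonzero $L^2$ solution of (\ref{schr}) such that $e^{-i\sigma t}\psi$ is $2\pi/\omega$-periodic for some real $\sigma$. The existence of such a state prevents complete ionization.

\subsection{Nature of the results}
Costin, Costin and Lebowitz \cite{CCL} reduced ionization, for compactly supported potentials, to a uniqueness statement for an overdetermined elliptic system. They verified it when $V$ and $\Omega/\sin\omega t$ are constant multiples of the characteristic function of $D$. Certain one-dimensional and radial potentials are treated in \cite{UAB}. Costin, Lebowitz and Tanveer \cite{CLT} proved ionization of hydrogen by $2\Omega(|x|)\sin(\omega t-\theta)$, with $\Omega$ smooth and strictly positive on a closed ball and zero outside. A point interaction in a dipole field is treated in \cite{CLS}, and periodic kicks in \cite{Bal}. For time decay in terms of the Floquet spectrum see \cite{GJY}.

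Bound states are known for forcing by delta functions \cite{CCLR,RCL}, and for potentials of noncompact support derived from breathers \cite{MSW}; see the review \cite{CLST}. None of these examples is bounded and compactly supported. It is therefore natural to ask whether every nonzero, smooth, compactly supported, monochromatic forcing ionizes.

We show that the answer is no (Theorem~\ref{T2}). We also show that it becomes yes under a mild condition on the zeros of the forcing (Theorem~\ref{T1}). This condition covers the forcings of \cite{CCL,CLT} just described, with any $V$ as above, and it allows nonradial profiles, changes of sign and several harmonics. Together the two theorems identify two as the critical order of vanishing. We do not classify the profiles with zeros of order two or higher, and we do not treat supports with holes.

\subsection{Strategy of the approach}
For a bound state, the Fourier modes in the open channels vanish outside $D$, as observed in \cite{CCL}. Their generating function $Y(z)$ solves the Schr\"odinger equation at complex times. Carleman estimates show that $Y$ is entire of small order and, for Lipschitz forcing, of minimal type near $\partial D$ (\S\ref{S3}). In suitable sectors the forcing dominates the time derivative, so that $Y$ is polynomially bounded there. The Phragm\'en--Lindel\"of theorem then concludes the proof (\S\ref{S4}). A generating function is used in \cite{CCL}, and a Phragm\'en--Lindel\"of argument in complex time in \cite{CLS}, in both cases for explicitly solvable equations.

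For the example (\S\ref{S5}) we interpolate the closed channels by an entire function of the channel index. Liouville's theorem shows that its values at the remaining integers solve the open channel equations. This device is modeled on the construction of Baker--Akhiezer functions \cite{Kri}.

\section{Link with Floquet theory, main results}\label{S2}

\subsection{Conditions on the forcing}
We call $D$ \emph{regular} if
\begin{equation}\label{reg}
\limsup_{x\to x_0}\frac{\operatorname{dist}(x,D)}{|x-x_0|}>0\qquad\text{for every }x_0\in\partial D .
\end{equation}
Closures of Lipschitz domains are regular. By the Lebesgue density theorem, (\ref{reg}) implies that $\partial D$ has measure zero.

A real continuous function $W$ on $D^\circ$ has \emph{subquadratic zeros} if for each compact $K\subset D^\circ$ there is $\gamma>0$ with the following property. For every $M>0$ and all sufficiently small $\ell$, each cube of side $\ell$ meeting $K$ contains a ball of radius $\gamma\ell$ on which
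\begin{equation}\label{subq}
|W|\ge M\ell^2 .
\end{equation}
This holds if $W\in C^1(D^\circ)$ and $\nabla W\ne0$ at the zeros of $W$ in $D^\circ$. It also holds if each such zero $x_0$ satisfies $|W(x)|/|x-x_0|^2\to\infty$ as $x\to x_0$. At $\partial D$, the function $W$ may jump or vanish to any order.

We consider three classes of forcing.
\begin{itemize}
\item[{\bf(H1)}] $D$ is regular and $\Omega=W(x)f(t)$. Here $f$ is a real trigonometric polynomial of degree $N$, and $W|_D$ is real and Lipschitz, with subquadratic zeros.
\item[{\bf(H2)}] $D$ is regular and all $\Omega_j|_D$ are Lipschitz. On $D^\circ$, the values of $\Omega_N$ are nonzero and omit some open sector with vertex $0$.
\item[{\bf(H3)}] $\Re(e^{-i\theta_0}\Omega_N)\ge c>0$ a.e.\ on $D$, for some $\theta_0\in\RR$. No regularity is assumed.
\end{itemize}

\begin{Theorem}\label{T1}
Assume {\bf(H1)}, {\bf(H2)} or {\bf(H3)}. Then the following hold for every $\omega>0$.

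(i) Equation (\ref{schr}) has no Floquet bound state.

(ii) If $|V(x)|\le C(1+|x|)^{-1-\epsilon}$ for some $\epsilon>0$, complete ionization occurs.

(iii) If $d=3$ and $V$ is bounded with compact support, condition {\bf(A)} of \cite{CCL} holds.
\end{Theorem}

Condition {\bf(A)} says that the homogeneous Laplace space integral equation has only the zero solution for $\Im\sigma\le0$. It excludes threshold resonances as well as eigenvalues. By \cite[Theorem 12]{CCL} it implies, for compactly supported $\psi_0\in C^4$, that the large time expansion of $\psi$ contains only decaying exponentials and powers $t^{-k/2}$ with $k\ge3$. For Coulomb potentials we prove only (i). For hydrogen with radial forcing as in \cite[Theorem 2]{CLT}, that theorem shows that (i) is equivalent to ionization.

\begin{Remark}\rm
The forcings of \cite{CCL,CLT} satisfy {\bf(H3)}. Let $D$ be a ball, and let $\chi\in C_c^\infty$ be positive in $D^\circ$ and zero elsewhere. The localized dipole $\chi(x)\,x_1\cos\omega t$ satisfies {\bf(H1)}. The wave $\chi(x)\cos(k\cdot x-\omega t)$ satisfies {\bf(H2)} if $|k|\operatorname{diam}D<2\pi$. For any real $W\in C_c^\infty$ supported in $D$, Sard's theorem applied to $W/\chi$ shows that $W+s\chi$ has subquadratic zeros for almost every $s$. Thus the smooth profiles for which (i) holds for all $V$, $f$ and $\omega$ at once are dense.
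\end{Remark}

\begin{Theorem}\label{T2}
For every $d\ge1$ and $\omega>0$ there are a ball $D$ centered at $0$ and real radial functions $V,W\in C_c^\infty(\RR^d)$ such that
\[
W=0\ \text{outside }D,\qquad W>0\ \text{in }D^\circ\setminus\{0\},\qquad W=c|x|^2+O(|x|^4),\quad c>0,
\]
and (\ref{schr}) with $\Omega=2W(x)\cos\omega t$ has a Floquet bound state.
\end{Theorem}

This $W$ satisfies (\ref{subq}) for some $M>0$, though not for every $M$.

\subsection{Reduction to a uniqueness statement}
Write a bound state as $\psi=e^{i\sigma t}\sum_ny_n(x)e^{in\omega t}$. Then $\sum\|y_n\|^2<\infty$ and
\begin{equation}\label{sys}
(-\Delta+V+\sigma+n\omega)y_n+\sum_{|j|\le N}\Omega_jy_{n-j}=0,\qquad n\in\ZZ .
\end{equation}
In particular $y_n\in H^2$.

\begin{Proposition}\label{rigid}
Assume {\bf(H1)}, {\bf(H2)} or {\bf(H3)}, and let $\sigma\in\CC$. Let $y_n\in H^2_{\rm loc}(\RR^d)$ solve (\ref{sys}), with $\sup_n\|y_n\|_{L^2(D)}<\infty$. If $y_n$ has compact support for all $n\le-m_0$, for some $m_0\ge1$, then $y_n=0$ for all $n$.
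\end{Proposition}

The proof occupies \S\ref{S3} and \S\ref{S4}.

\begin{proof}[Proof of Theorem~\ref{T1}]
(i) We use Kato's theorem \cite{Kato}: if $|V(x)|\le k/|x|$ near infinity and $E>k^2$, an $L^2$ solution of $(-\Delta+V-E)v=0$ near infinity vanishes outside a ball. It applies to $y_n$ as soon as $-\sigma-n\omega>k^2$. Proposition~\ref{rigid} then gives $\psi=0$.

(ii) Let $U(t,s)$ be the propagator, and suppose that the periodic potential, multiplied by $(1+|x|)^{1+\epsilon}$, is continuous in $t$ with values in $L^\infty$. Kitada and Yajima \cite{KY} proved that the wave operator $\text{s-}\!\lim_{t\to\infty}U(0,t)e^{it\Delta}$ then exists, and that its range is the continuous subspace of $U(2\pi/\omega,0)$. By (i) this subspace is all of $L^2$. Hence $\|\psi(t)-e^{it\Delta}\psi_+\|\to0$ for some $\psi_+\in L^2$, and free solutions leave every ball.

(iii) Absorb $\Omega_0$ into $V$. By \cite[\S4, Proposition 14]{CCL}, if {\bf(A)} fails, then (\ref{sys}) has a nonzero solution, square summable in $L^2(D)$, with $y_n$ compactly supported for all $n<0$. This contradicts Proposition~\ref{rigid}.
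\end{proof}

\section{Growth of the generating function}\label{S3}

Let $y$ be as in Proposition~\ref{rigid}. An $H^2_{\rm loc}$ solution of $(-\Delta+V+{\rm const})v=0$ in a connected open set is zero if it vanishes on a nonempty open subset. This is the unique continuation theorem \cite[Theorem XIII.63]{RS}, applied away from the points $x_k$. It shows that
\[
y_{-m}=0\ \text{ outside }D\qquad(m\ge m_0).
\]
After a translation we may assume $0\notin D$.

\subsection{A Carleman estimate}
Put $\|Q\|_{\rm Lip}=\|Q\|_\infty+\|\nabla Q\|_\infty$.

\begin{Lemma}\label{carl}
Let $K\subset\RR^d\setminus\{0\}$ be compact, and let $g=|x|^2$ or $g=|x|^{-1}$. There is $C$ such that
\begin{equation}\label{C}
\tau^{3/2}\|e^{\tau g}v\|+\tau^{1/2}\|e^{\tau g}v\|_{H^1}\le C\|e^{\tau g}(-\Delta+Q)v\|
\end{equation}
for all complex Lipschitz $Q$, all $\tau\ge C(1+\|Q\|_{\rm Lip}^{1/2})$ and all $v\in H^2$ supported in $K$. For $g=|x|^2$, any real constant may be added to $Q$ without changing $C$ or the range of $\tau$.
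\end{Lemma}

Estimates of this type are well known. The exponents $2/3$ and $1/2$ that they produce below are those of quantitative unique continuation for bounded and for differentiable potentials \cite{Mes,Bak}. A proof is given in Appendix~\ref{AppA}.

\subsection{The generating function}
\begin{Lemma}\label{decay}
For $m\ge m_0$ we have $\|y_{-m}\|_{H^2}\le C^mm^{-3m/(2N)}$.
\end{Lemma}
\begin{proof}
Apply (\ref{C}) to $y_{-m}$, with $g=|x|^2$ and $Q=-m\omega$. By (\ref{hardy}), the term $(V+\sigma)y_{-m}$ is absorbed for $\tau\ge\tau_0$, with $\tau_0$ independent of $m$. Therefore $\mu_m=\sup_{k\ge m}\|e^{\tau g}y_{-k}\|_{L^2(D)}$ satisfies
\[
\mu_m\le C\tau^{-3/2}\mu_{m-N}\qquad(m\ge m_0).
\]
Also $\mu_m\le Ce^{C\tau}$. Iterating $\lfloor(m-m_0)/N\rfloor$ times and taking $\tau=m$ gives the bound in $L^2$. The bound in $H^2$ follows from (\ref{sys}).
\end{proof}

It follows that
\[
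Y(z)=\sum_{m\ge m_0}y_{-m}z^m
\]
is an entire $H^2$ valued function of order at most $2N/3$, which vanishes for $x\notin D$. Set
\[
Q(z)=\sum_{|j|\le N}\overline{\Omega_j}\,z^j,\qquad P(z)=-\Delta+V+\sigma+Q(z),\qquad p=m_0+N .
\]
Then (\ref{sys}) gives
\begin{equation}\label{eqY}
P(z)Y(z)=\omega zY'(z)+F(z),\qquad \|F(z)\|\le C|z|^p\quad(|z|\ge1),
\end{equation}
where $F$ is a Laurent polynomial whose coefficients vanish outside $D$.

For a Hilbert space $X$, let $\|v\|_{X,R}$ be the root mean square of $\|v(z)\|_X$ on the circle $|z|=R\ge1$. By Lemma~\ref{decay}, $R^m\|y_{-m}\|\le2^{-m}$ for $m\ge CR^{2N/3}$. Parseval's identity thus gives, for every weight $\rho(x)\ge0$ bounded on $D$,
\begin{equation}\label{bern}
\|\rho\,zY'\|_{L^2,R}\le CR^{2N/3}\|\rho Y\|_{L^2,R}+C\sup_D\rho .
\end{equation}

\subsection{Growth near the boundary}
\begin{Lemma}\label{bdry}
Assume {\bf(H1)} or {\bf(H2)}. Then $\|Y(z)\|_{H^1}\le Ce^{C|z|^{N/2}}$. Moreover, for each $\epsilon>0$ there is an open set $O\supset\partial D$ such that $\|Y(z)\|_{H^1(O)}\le e^{\epsilon|z|^{N/2}}$ for all large $|z|$.
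\end{Lemma}
\begin{proof}
Since $Y$ vanishes outside $D$, we may replace the $\Omega_j$ in (\ref{eqY}) by bounded Lipschitz extensions of $\Omega_j|_D$. Then $\|Q(z)\|_{\rm Lip}\le CR^N$ on $|z|=R$.

Let $\chi$ be a smooth cutoff, $0\le\chi\le1$, and let $\tau=\kappa R^{N/2}$ with $\kappa>0$ fixed. Suppose that (\ref{C}) applies to $v=\chi Y(z)$ on $|z|=R$, and take the mean over this circle. For large $R$, the term containing $V+\sigma$ is absorbed by (\ref{hardy}). The term containing $zY'$ is absorbed by (\ref{bern}), because $R^{2N/3}=o(\tau^{3/2})$. We obtain
\begin{equation}\label{loc}
\|e^{\tau g}\chi Y\|_{H^1,R}\le CR^p\sup_De^{\tau g}+C\|e^{\tau g}[\Delta,\chi]Y\|_{L^2,R}.
\end{equation}
Note also that $\|Y(z)\|_X\le C\|Y\|_{X,2|z|}$, by the Cauchy--Schwarz inequality. The first assertion follows on taking $\chi=1$, $g=|x|^2$ and $\kappa$ large.

Fix $x_0\in\partial D$ and define
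\[
h(\delta)=\limsup_{R\to\infty}R^{-N/2}\log^+\|Y\|_{H^1(B(x_0,\delta)),R},\qquad h_0=\lim_{\delta\downarrow0}h(\delta)<\infty .
\]
By (\ref{reg}) there are $\gamma\in(0,1)$ and points $x'\to x_0$ such that $\operatorname{dist}(x',D)\ge\gamma\delta$, where $\delta=|x'-x_0|>0$. Take $\chi=1$ on $B(x',3\delta)$, with support in $B(x',4\delta)$, and take $g=\delta/|x-x'|$.

We rescale Lemma~\ref{carl} from the annulus $\gamma\le|x|\le4$. This multiplies $Q$ by $\delta^2$. Hence (\ref{C}) holds, with a constant depending on $\delta$, as soon as $\tau\ge C_\gamma(1+\delta R^{N/2})$. So for any given $\kappa>0$, (\ref{loc}) is valid when $\delta$ is small and $R$ is large.

Now $g\le1/\gamma$ on $D$, $g\ge1/2$ on $B(x_0,\delta)$, and $g\le1/3$ on $\operatorname{supp}\nabla\chi$. Therefore
\[
h(\delta)\le\max\{\kappa/\gamma,\ h(5\delta)-\kappa/6\}.
\]
Letting $\delta\to0$ we get $h_0\le\max\{\kappa/\gamma,h_0-\kappa/6\}$, so $h_0\le\kappa/\gamma$. Since $\kappa$ is arbitrary, $h_0=0$. The second assertion follows from the compactness of $\partial D$.
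\end{proof}

\section{Proof of Proposition~\ref{rigid}}\label{S4}

\subsection{Lower bounds in sectors}
The set
\[
\Sigma_\eta=\{z\ne0:\ |\arg(e^{-i\theta_0}z^N)|\le\eta\}
\]
consists of $N$ sectors, separated by gaps of opening $(2\pi-2\eta)/N$.

Under {\bf(H3)} we take $\theta_0$ from the hypothesis, $\eta=2\pi/5$ and $G=D$. Under {\bf(H1)} or {\bf(H2)} we put $G=\{x\in D^\circ:\Omega_N(x)\ne0\}$, and choose $\theta_0$ and $\eta>0$ so that
\begin{equation}\label{theta}
\vartheta(x):=\arg\big(e^{i\theta_0}\overline{\Omega_N(x)}\big)\quad\text{satisfies}\quad|\vartheta|\le\pi-4\eta\ \text{ on }G .
\end{equation}
Under {\bf(H2)} this is possible by hypothesis. Under {\bf(H1)} we arrange $\vartheta=\pm\pi/2$ and $\eta=\pi/8$.

\begin{Lemma}\label{coer}
Let $O=\RR^d$ under {\bf(H3)}. Under {\bf(H1)} or {\bf(H2)}, let $O$ be open with compact closure in $G$. There is $C$ such that
\[
|z|^N\|\rho v\|\le C\|\rho P(z)v\|+C|z|^{N/2}\|v\nabla\rho\|
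\]
for all $z\in\Sigma_\eta$ with $|z|\ge C$, all real $\rho\in C_c^\infty(O)$, and all $v\in H^2$ vanishing outside $D$.
\end{Lemma}

\begin{Lemma}\label{res}
Assume {\bf(H1)} or {\bf(H2)}. Let $K\subset D^\circ$ be compact and let $A>0$. For all sufficiently large $z\in\Sigma_\eta$ and all $v\in H^2$ supported in $K$,
\[
A|z|^{N/2}\|v\|\le\|P(z)v\| .
\]
\end{Lemma}

Both lemmas are proved in Appendix~\ref{AppB}. The next one lets us discard the term $zY'$ in (\ref{eqY}).

\begin{Lemma}\label{iter}
Let $0<\eta''<\eta'<\pi$. There is $c>0$ with the following property. Let $v$ be entire with values in a Hilbert space, let $\Lambda,b,R>0$, and suppose that
\[
\|v(z)\|\le\Lambda^{-1}|z|\,\|v'(z)\|+b\qquad(z\in\Sigma_{\eta'},\ R/2\le|z|\le2R).
\]
Then for $z_0\in\Sigma_{\eta''}$ with $|z_0|=R$,
\[
\|v(z_0)\|\le2^{1-c\Lambda}\max_{|z|\le2R}\|v(z)\|+2b .
\]
\end{Lemma}
\begin{proof}
For small $c$, the hypothesis holds on the disk $|z-z_0|\le4cR$. Let $M_i$ be the maximum of $\|v\|$ on $|z-z_0|\le4iR/\Lambda$. Cauchy's inequality on circles of radius $4R/\Lambda$ gives $M_i\le\frac12M_{i+1}+b$ whenever $i+1\le c\Lambda$. Now iterate.
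\end{proof}

\subsection{$Y$ is a polynomial on $G$}
We use the following form of the Phragm\'en--Lindel\"of theorem. An entire function of order at most $\varrho$ which is $O(|z|^p)$ on the sides of a sector of opening less than $\pi/\varrho$ is $O(|z|^p)$ in that sector. It extends to vector valued functions by taking scalar products.

\smallskip
\emph{Case} {\bf(H3)}. Apply Lemma~\ref{coer} to $Y$, with $\rho=1$ near $D$. By (\ref{eqY}), the hypothesis of Lemma~\ref{iter} holds in $\Sigma_\eta$ for large $R$, with $\Lambda=cR^N$ and $b=CR^p$. Since $Y$ has order at most $2N/3<N$, we get $\|Y(z)\|=O(|z|^p)$ in $\Sigma_{\pi/3}$. The gaps have opening $4\pi/(3N)<3\pi/(2N)$. Hence $Y$ is a polynomial of degree at most $p$.

\smallskip
\emph{Cases} {\bf(H1)} \emph{and} {\bf(H2)}. Given $\epsilon>0$, take $O$ from Lemma~\ref{bdry}. Choose $\chi\in C_c^\infty(D^\circ)$ equal to $1$ near the compact set $D\setminus O$. Then $v=\chi Y$ satisfies
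\[
P(z)v=\omega zv'+\chi F-[\Delta,\chi]Y,
\]
and the last two terms are $O(e^{\epsilon|z|^{N/2}})$. By Lemma~\ref{res}, the hypothesis of Lemma~\ref{iter} holds for large $R$ with $b=e^{\epsilon(2R)^{N/2}}$ and $\Lambda=AR^{N/2}$, where $A$ is as large as we wish. For large $A$, the factor $2^{-c\Lambda}$ outweighs the global bound of Lemma~\ref{bdry}. That lemma also controls $(1-\chi)Y$. Since $\epsilon$ is arbitrary, we conclude that
\begin{equation}\label{min}
\log^+\|Y(z)\|=o(|z|^{N/2})\qquad(z\to\infty,\ z\in\Sigma_{\eta/2}).
\end{equation}

Let $B$ be a ball with closure in $G$. Choose $\varphi\in C_c^\infty(G)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B$. Put
\[
\rho=e^{s\varphi}-1,\qquad s=\kappa R^{N/2},
\]
so that $|\nabla\rho|\le Cs(\rho+1)$. For $z\in\Sigma_{\eta/2}$ with $R/2\le|z|\le2R$, Lemma~\ref{coer} gives
\[
R^N\|\rho Y\|\le C|z|\,\|\rho Y'\|+Ce^sR^p+C\kappa R^N\big(\|\rho Y\|+\|Y\|\big),
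\]
with $C$ independent of $\kappa$ and $R$. Fix $\kappa>0$ so small that the term $C\kappa R^N\|\rho Y\|$ is absorbed. By (\ref{min}), $\|Y\|\le e^s$ for large $R$.

Lemma~\ref{iter} now applies to $v=\rho Y$, with $\Lambda=cR^N$ and $b=Ce^sR^p$. It gives $\|\rho Y(z)\|\le Ce^sR^p$ for $z\in\Sigma_{\eta/4}$, $|z|=R$. Since $\rho=e^s-1$ on $B$,
\[
\|Y(z)\|_{L^2(B)}=O(|z|^p)\qquad(z\to\infty,\ z\in\Sigma_{\eta/4}).
\]
The order of $Y$ is at most $N/2$, and the gaps have opening less than $2\pi/N$. Hence $Y|_B$ is a polynomial of degree at most $p$.

\subsection{End of the proof}
In all three cases $y_n=0$ a.e.\ on $G$ for $n<-p$. Suppose that this holds for all $n\le n_1$. The derivatives of a Sobolev function vanish a.e.\ on its zero set, so $\Delta y_n=0$ a.e.\ on $G$ for these $n$. Equation (\ref{sys}) with $n=n_1+1-N$ then reduces on $G$ to $\Omega_{-N}y_{n_1+1}=0$. By induction, every $y_n$ vanishes a.e.\ on $G$.

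All the $\Omega_j$ vanish a.e.\ outside $G$. Hence $(-\Delta+V+\sigma+n\omega)y_n=0$ in $\RR^d$. Since $G$ has nonempty interior, unique continuation gives $y_n=0$. \qed

\section{Example: a Floquet bound state}\label{S5}

We prove Theorem~\ref{T2}. The scaling $\psi(\lambda x,\lambda^2t)$ multiplies the frequency by $\lambda^2$, so it suffices to find one $\omega$ for which the theorem holds. Let $D$ be the closed unit ball and $r=|x|$.

\subsection{The unperturbed state and the forcing}
The positive first Dirichlet eigenfunction of $D$ extends to a radial solution of the Helmholtz equation in $\RR^d$, with a simple zero at $r=1$. Let $a$ be a smooth radial function which equals this solution in a neighborhood of $D$, is negative for $r>1$, and equals minus the Green function of $-\Delta+1$ for large $r$. Then
\[
V_0:=\frac{\Delta a}{a}-1\in C_c^\infty,\qquad La=0,\qquad\text{where }L=-\Delta+V_0+1 .
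\]
Fix $\omega>\|V_0\|_\infty$. For $j\ge1$ we have $L+j\omega\ge1$. By elliptic regularity, for each $k\ge0$,
\begin{equation}\label{inv}
\sup_{j\ge1}\|(L+j\omega)^{-1}\|_{H^k\to H^{k+2}}<\infty .
\end{equation}

For $0<\epsilon\le1$ define, in $D^\circ$,
\begin{equation}\label{defT}
\begin{gathered}
T(r)=\log\epsilon-\omega\int_0^r\frac{1}{a(s)^2s^{d-1}}\int_0^sa(u)^2u^{d-1}\,du\,ds,\\
S=e^T,\qquad W=|\nabla T|^2S .
\end{gathered}
\end{equation}
The function $T$ is smooth in $D^\circ$ and satisfies $\nabla\cdot(a^2\nabla T)=-\omega a^2$. Equivalently,
\begin{equation}\label{transp}
Xa=0,\qquad\text{where }X=2\nabla T\cdot\nabla+\Delta T+\omega .
\end{equation}
We have $T'<0$ for $0<r<1$, and $W=\epsilon\,\omega^2d^{-2}r^2+O(r^4)$ at the origin.

As $r\uparrow1$ we have $T\sim-c/(1-r)$ with $c>0$, while $1/a$ and each derivative of $T$ and of $1/a$ grow at most like a power of $1/(1-r)$. Let $\phi$ be any polynomial in $T$, $1/a$ and their derivatives. Then $S^j\phi$, extended by zero, is smooth in $\RR^d$, and
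\begin{equation}\label{flat}
\|S^j\phi\|_{C^k}\le C_{k,\phi}\,\epsilon^{1/2}j^k\qquad(j\ge1).
\end{equation}
All such products are extended by zero from now on. In particular, $W$ has the properties listed in Theorem~\ref{T2}.

To motivate what follows, note that by (\ref{transp}) the functions $v_m=aS^m/(m!)^2$, with $v_0=a$, satisfy
\[
(L-m\omega)v_m+Wv_{m-1}=0\qquad(m\ge1).
\]
So the leading contribution to every open channel has compact support. We now correct $V_0$ to obtain an exact solution.

\subsection{Interpolation in the channel index}
Let $(y_j,w_j)_{j\ge1}$ be a bounded sequence of pairs of real radial functions in $H^k(\RR^d)$, where $k>d/2+1$ is an integer. Put $c_j=2\Gamma'(j)/\Gamma(j)$ and
\[
\alpha_j=\frac{S^jy_j}{((j-1)!)^2},\qquad
\beta_j=\frac{S^j\big(w_j+(c_j-T)y_j\big)}{((j-1)!)^2},\qquad\beta=\sum_{j\ge1}\beta_j .
\]
For $x\in D^\circ$ and $\nu\in\CC$ define
\begin{equation}\label{defu}
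\Phi(\nu)=a+\sum_{j\ge1}\Big(\frac{\alpha_j}{(\nu+j)^2}+\frac{\beta_j}{\nu+j}\Big),\qquad
u(\nu)=\frac{S^\nu\,\Phi(\nu)}{\Gamma(\nu+1)^2}.
\end{equation}
As $h\to0$ we have $\Gamma(1-j+h)^{-2}=((j-1)!)^2h^2\big(1-c_jh+O(h^2)\big)$. Hence $u$ is entire in $\nu$, and
\begin{equation}\label{interp}
u(-j)=y_j,\qquad\partial_\nu u(-j)=w_j\qquad(j\ge1).
\end{equation}
We extend (\ref{interp}) to $j=0$ by the definitions
\[
y_0=\Phi(0),\qquad w_0=\partial_\nu\Phi(0)+(T-c_1)\Phi(0).
\]
The correction to the potential is
\begin{equation}\label{defq}
q=a^{-1}\big(X-|\nabla T|^2\big)\beta\ \text{ in }D^\circ,\qquad q=0\ \text{ elsewhere}.
\end{equation}

\begin{Lemma}\label{fix}
For small $\epsilon$ there is a sequence $(y_j,w_j)_{j\ge1}$, bounded in every $H^k$, such that in $\RR^d$, for all $j\ge1$,
\begin{equation}\label{closed}
\begin{aligned}
(L+q+j\omega)y_j+W(y_{j-1}+y_{j+1})&=0,\\
(L+q+j\omega)w_j+W(w_{j-1}+w_{j+1})&=\omega y_j .
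\end{aligned}
\end{equation}
The corresponding $q$ is real, radial and in $C_c^\infty$.
\end{Lemma}
\begin{proof}
Let $\mathcal B_k$ be the Banach space of bounded sequences of pairs of real radial $H^k$ functions. Write (\ref{closed}) as $\mathfrak L(y,w)=\mathfrak N(y,w)$, where
\[
\mathfrak L(y,w)_j=\big((L+j\omega)y_j,\ (L+j\omega)w_j-\omega y_j\big).
\]
By (\ref{inv}), $\mathfrak L^{-1}$ is bounded from $\mathcal B_{k-1}$ to $\mathcal B_{k+1}$.

We use (\ref{flat}) and the factorials in $\alpha_j,\beta_j$. They show that $(y,w)\mapsto q$ is a linear map $\mathcal B_k\to H^{k-1}$ of norm $O(\epsilon^{1/2})$. They also show that $Wy_0$ and $Ww_0$ are affine functions of $(y,w)$ with values in $H^k$, whose constant and linear parts are $O(\epsilon^{1/2})$.

Since $H^{k-1}$ is an algebra, $\mathfrak N:\mathcal B_k\to\mathcal B_{k-1}$ is a continuous quadratic polynomial, all of whose coefficients are $O(\epsilon^{1/2})$. For one fixed $k$ and small $\epsilon$, the map $\mathfrak L^{-1}\mathfrak N$ is therefore a contraction of the unit ball of $\mathcal B_k$. It sends $\mathcal B_{k'}$ into $\mathcal B_{k'+1}$ for every $k'\ge k$. So its fixed point lies in all these spaces, and $q$ is smooth.
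\end{proof}

\begin{Lemma}\label{liou}
For this sequence, and for all $\nu\in\CC$ and $x\in D^\circ$,
\[
\mathcal E(\nu):=(L+q-\nu\omega)u(\nu)+W\big(u(\nu-1)+u(\nu+1)\big)=0 .
\]
\end{Lemma}
\begin{proof}
Fix $x$. By (\ref{interp}), the two equations (\ref{closed}) say that $\mathcal E(-j)=\partial_\nu\mathcal E(-j)=0$ for $j\ge1$. Hence $E(\nu)=\Gamma(\nu+1)^2S^{-\nu}\mathcal E(\nu)$ is entire. From (\ref{defT}) and (\ref{defu}) we compute
\begin{multline*}
E(\nu)=(L+q)\Phi(\nu)-\nu X\Phi(\nu)\\
+\nu^2|\nabla T|^2\big(\Phi(\nu-1)-\Phi(\nu)\big)+\frac{WS}{(\nu+1)^2}\Phi(\nu+1).
\end{multline*}
On the circles $|\nu|=n+\frac12$ we have $|\nu+j|\ge\frac12$ and $|\nu/(\nu+j)|\le1+2j$ for all $j\ge0$. The functions $\alpha_j,\beta_j$ and their derivatives decay faster than any power of $j$. By dominated convergence, as $n\to\infty$,
\[
\nu\big(\Phi(\nu)-a\big)\to\beta,\qquad\nu^2\big(\Phi(\nu-1)-\Phi(\nu)\big)\to\beta,
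\]
uniformly on these circles, and the same holds for the derivatives in $x$. Since $La=Xa=0$, it follows that
\[
E(\nu)\to qa-X\beta+|\nabla T|^2\beta ,
\]
and this limit is zero by (\ref{defq}). The maximum principle gives $E\equiv0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
For $m\ge1$ put
\[
y_{-m}=u(m)=\frac{S^m\Phi(m)}{(m!)^2}\ \text{ in }D^\circ,\qquad y_{-m}=0\ \text{ elsewhere},
\]
and extend $y_0$ by $a$ outside $D^\circ$. By (\ref{flat}) these functions are smooth. We claim that
\begin{equation}\label{final}
(L+q+n\omega)y_n+W(y_{n-1}+y_{n+1})=0\quad\text{in }\RR^d,\qquad n\in\ZZ .
\end{equation}
For $n\ge1$ this is (\ref{closed}). For $n\le0$ it holds in $D^\circ$ by Lemma~\ref{liou} with $\nu=-n$. It holds outside $D$ because $q=W=0$ there and $La=0$.

As $n\to-\infty$, $\|y_n\|_{H^2}$ decays factorially. For large positive $n$, (\ref{final}) gives $\|y_n\|\le Cn^{-1}(\|y_{n-1}\|+\|y_{n+1}\|)$. By iteration the bounded sequence $\|y_n\|$ decays faster than any power, and by (\ref{final}) so does $\|y_n\|_{H^2}$. Therefore
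\[
\psi(x,t)=e^{it}\sum_{n\in\ZZ}y_n(x)e^{in\omega t}
\]
is an $L^2$ solution of (\ref{schr}), with $V=V_0+q$ and $\Omega=2W\cos\omega t$. It is not zero, since $y_0=a\ne0$ outside $D$. \qed

\section{Appendixes}
\renewcommand{\thesubsection}{\Alph{subsection}}

\subsection{Proof of Lemma~\ref{carl}}\label{AppA}
By density, after enlarging $K$ slightly, we may assume that $v$ is smooth. Put $w=e^{\tau g}v$. Then $e^{\tau g}(-\Delta+Q)v=\mathfrak Sw+\mathfrak Aw$, where
\[
\mathfrak S=-\Delta-\tau^2|\nabla g|^2+\Re Q,\qquad\mathfrak A=2\tau\nabla g\cdot\nabla+\tau\Delta g+i\Im Q .
\]
We have $\|\mathfrak Sw+\mathfrak Aw\|^2\ge\|\mathfrak Sw\|^2+2\Re\langle\mathfrak Sw,\mathfrak Aw\rangle$. Integration by parts gives
\begin{multline}\label{comm}
2\Re\langle\mathfrak Sw,\mathfrak Aw\rangle=4\tau\int g''(\nabla w,\nabla\overline w)+4\tau^3\int g''(\nabla g,\nabla g)|w|^2\\
+O\big(\tau(1+\|\nabla Q\|_\infty)\|w\|^2+\|\nabla Q\|_\infty\|\nabla w\|\,\|w\|\big),
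\end{multline}
where $g''$ is the Hessian.

For $g=|x|^2$, the first two terms are at least $c(\tau\|\nabla w\|^2+\tau^3\|w\|^2)$. They dominate the error when $\tau^2\ge C(1+\|\nabla Q\|_\infty)$. Only $\nabla Q$ enters this argument, which also proves the last assertion of the lemma.

For $g=1/r$, $r=|x|$, we have $g''\ge-r^{-3}$, $g''(\nabla g,\nabla g)=2r^{-7}$ and $|\nabla g|^2=r^{-4}$. Furthermore,
\begin{align*}
\|\mathfrak Sw\|^2&\ge6\tau\Re\langle\mathfrak Sw,r^{-3}w\rangle-9\tau^2\|r^{-3}w\|^2\\
&\ge6\tau\int r^{-3}|\nabla w|^2-6\tau^3\int r^{-7}|w|^2-C\big(\tau^2+\tau\|Q\|_\infty\big)\|w\|^2 .
\end{align*}
Adding this to (\ref{comm}) leaves $2\tau\int r^{-3}|\nabla w|^2+2\tau^3\int r^{-7}|w|^2$. This dominates the errors when $\tau^2\ge C(1+\|Q\|_{\rm Lip})$. \qed

\subsection{Proof of Lemmas~\ref{coer} and~\ref{res}}\label{AppB}

\begin{proof}[Proof of Lemma~\ref{coer}]
Under {\bf(H3)}, let $\mu$ be the constant $e^{i\theta_0}|z|^N/z^N$. Otherwise let $\mu=e^{-i\vartheta/2}$, which is Lipschitz on $O$. The leading term of $Q(z)$ is $\overline{\Omega_N}z^N$. By {\bf(H3)} or (\ref{theta}), for large $z\in\Sigma_\eta$ we have
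\[
\Re\mu\ge c,\qquad\Re\big(\mu Q(z)\big)\ge c|z|^N\quad\text{a.e.\ on }O\cap D .
\]
Multiply $P(z)v$ by $\mu\rho^2\overline v$, integrate, and take the real part. Using (\ref{hardy}) for $\rho v$, we get
\begin{multline*}
c\|\rho\nabla v\|^2+c|z|^N\|\rho v\|^2\le\|\rho P(z)v\|\,\|\rho v\|\\
+C\big(\|\rho\nabla v\|+\|\rho v\|+\|v\nabla\rho\|\big)\big(\|\rho v\|+\|v\nabla\rho\|\big).
\end{multline*}
For large $|z|$ this yields $|z|^N\|\rho v\|^2\le C\|\rho P(z)v\|\,\|\rho v\|+C\|v\nabla\rho\|^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{res}]
Under {\bf(H2)} we have $G=D^\circ$, and it suffices to apply Lemma~\ref{coer} with $\rho=1$ near $K$.

Under {\bf(H1)} we use a decomposition into cubes, in the manner of Fefferman and Phong \cite{Fef}. Here $Q(z)=\lambda(z)W$. For large $z\in\Sigma_\eta$ we have $|\lambda|\ge c|z|^N$ and $|\Im\lambda|\ge|\lambda|/2$. Let $\phi=(-\Delta+\lambda W)v$. The imaginary part of $\langle\phi,v\rangle$ gives $|\lambda|\,\big|\int W|v|^2\big|\le2\|\phi\|\,\|v\|$. The real part then gives
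\begin{equation}\label{grad}
\|\nabla v\|^2\le3\|\phi\|\,\|v\| .
\end{equation}

Fix $M$, and tile $\RR^d$ by cubes of side $\ell=(M|\lambda|)^{-1/4}$. For large $|z|$, each cube meeting $K$ contains a ball of radius $\gamma\ell$ on which (\ref{subq}) holds. On that ball $W$ has constant sign. Let $U$ be the union of the concentric balls of half the radius. Choose a smooth real $\chi$, supported in the larger balls, such that
\[
|\chi|\le1,\qquad|\chi|=1\text{ on }U,\qquad\chi W\ge0,\qquad|\nabla\chi|\le C/\ell .
\]
Since $|\lambda|M\ell^2=\ell^{-2}$, the imaginary part of $\langle\phi,\chi v\rangle$ gives
\[
\tfrac12\ell^{-2}\|v\|_{L^2(U)}^2\le\|\phi\|\,\|v\|+C\ell^{-1}\|\nabla v\|\,\|v\| .
\]
Poincar\'e's inequality in each cube gives $\|v\|^2\le C\|v\|_{L^2(U)}^2+C\ell^2\|\nabla v\|^2$. Combining these two inequalities with (\ref{grad}), we obtain
\[
\|v\|\le C\ell^2\|\phi\|,\qquad\|\nabla v\|\le C\ell\|\phi\|,
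\]
where $C$ depends only on $\gamma$ and $d$. By (\ref{hardy}), $\|(V+\sigma)v\|\le\frac12\|\phi\|$ for small $\ell$. Hence $(M|\lambda|)^{1/2}\|v\|\le2C\|P(z)v\|$. Since $M$ is arbitrary, the lemma follows.
\end{proof}

\end{document}
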